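# Meixner functions and random tilings of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a 5-parameter family of Gibbs measures on lozenge tilings of the whole plane. They arise from the uniformly random tiling of a hexagon when its six sides are moved to complex positions, much as the z-measures arise from the Meixner ensembles. The measures are determinantal, and their kernel is the integral of a product of three Gauss hypergeometric functions. They are pairwise disjoint, they freeze at infinity in six sectors, and along six rays they approach the gamma kernel process. It follows that the uniform dimer model on the honeycomb lattice has a continuum of extreme Gibbs measures that charge every possible local pattern and are not invariant under any nonzero translation.

## Introduction

**Main definitions and motivations.** A *lozenge* is the union of two adjacent faces of the triangular lattice, and a *patch* is a finite set of nonoverlapping lozenges. A probability measure on lozenge tilings of the plane is a *Gibbs measure* if any two patches covering the same region are equally likely to occur in the random tiling. It has *full support* if every patch that occurs in some tiling has positive probability. Every Gibbs measure is, in a unique way, a mixture of *extreme* ones [Ge, Ch. 7].

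Measures with such a uniformity property are a basic object of asymptotic representation theory. On standard Young tableaux they encode the characters of the infinite symmetric group. On Gelfand–Tsetlin schemes, which are tilings of a half-plane, they encode the characters of $U(\infty)$. Each case has a distinguished family obtained by analytic continuation from a finite model: the z-measures [BO1] and the zw-measures [BO3].

For the whole plane, the theory has been developed under the assumption of translation invariance. There is exactly one invariant ergodic Gibbs measure of each nondegenerate slope [Sh], and it is known explicitly [Ke], [KOS]. These measures describe the local limits of random tilings throughout the liquid region of a simply connected domain [Ag]. Without invariance there are easy examples with a frozen part, such as a single tiling admitting no local moves, but they forbid some patches.

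So one is led to ask whether *an extreme Gibbs measure of full support must be translation invariant*. For the planar Ising model, all Gibbs measures are invariant by the Aizenman–Higuchi theorem [Ai], [Hi]. We show that for tilings the answer is negative. The counterexamples come from a whole-plane analog of the z-measures.

**The results.** Realize the triangular lattice in the plane $u_1+u_2+u_3=0$ by the lines $u_i\in\mathbb Z$. Its triangles are labelled by triples of half-integers and are colored white and black (section 1). Take three pairs $(z_i,z_i')$, each in the principal or complementary series of [BO1], with $\sum_i(z_i+z_i')=0$. One should picture a hexagon with sides on the lines $u_i=-z_i$ and $u_i=-z_i'$. For half-integers $x,y$ set
$$
\Phi_i(x,y;w)=(z_i+x+\tfrac12)_{y-x}\,(z_i'+x+\tfrac12)_{y-x}\,
\frac{F(\frac12-z_i-x,\ \frac12-z_i'-x;\ y-x+1;\ w)}{\Gamma(y-x+1)},
$$
where $(a)_m=\Gamma(a+m)/\Gamma(a)$ and $F$ is the Gauss hypergeometric function. Up to simple factors these are the functions $\psi_a$ of [BO1], the analytically continued Meixner functions.

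(1) There is a Gibbs measure $M_{\mathbf z}$ under which the lozenges with white halves $x^1,\dots,x^n$ and black halves $y^1,\dots,y^n$ all occur with probability $\det[G(x^j,y^k)]$, where
$$
G(x,y)=\int_{-\infty}^0\ \prod_{i=1}^3\Phi_i(x_i,y_i;w)\,dw .
$$
For integral parameters, the same integral taken from $1$ to $0$ gives the uniformly random tiling of an ordinary hexagon.

(2) The lozenges crossing a line $u_3=\mathrm{const}$ form a determinantal process with correlation operator
$$
\frac{2\sin\pi z_3\,\sin\pi z_3'}{\cosh(2\pi\sqrt D)+\cos\pi(z_3-z_3')},
$$
where $D$ is an explicit second order difference operator.

(3) At infinity, $M_{\mathbf z}$ freezes in six sectors. Along each of the six rays separating them it approaches a gamma kernel process, which is the limit of the z-measures as $\xi\to1$. The translation invariant measures of [Ke], [KOS] are limits of $M_{\mathbf z}$ for large parameters.

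(4) The measures $M_{\mathbf z}$ are pairwise disjoint (mutually singular). Almost every extreme component of $M_{\mathbf z}$ has full support and is not invariant under any nonzero translation.

We do not classify all Gibbs measures, and we do not identify the extreme components of $M_{\mathbf z}$.

**The method.** The z-measures have explicit positive weights, and the task in [BO1] is to find their kernel. Here the kernel is given, and the task is to prove that it defines a positive measure.

We start from an idea of Kuperberg [Ku]: after a gauge transformation, the adjacency matrix of a hexagon is the raising operator in a tensor product of three $\mathfrak{sl}(2)$-modules. We use infinite-dimensional unitary modules instead, and we compute a regularized inverse of the resulting matrix in two ways. The first computation gives the symmetric integral above. The second singles out one lattice direction and expresses the inverse through $D$. In the second form we recognize the limit of a finite model with positive weights, namely a trapezoid glued to its mirror image.

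**Other non-invariant measures.** Borodin and Shlosman [BS] found non-invariant Gibbs measures for tilings with nonuniform weights, such as $q^{\mathrm{volume}}$. Those measures are still invariant along one lattice direction. We are not aware of an earlier extreme, non-invariant example of full support for the uniform model.

**Organization of the paper.** Section 1 treats the ordinary hexagon and defines the kernel. Section 2 contains the two computations of the regularized inverse. In section 3 we construct the measures. Section 4 is devoted to their limits and their extreme components.

## 1. Tilings and hexagons

Let $\mathbb Z'=\mathbb Z+\frac12$, and write $\sigma(x)=x_1+x_2+x_3$. A triple $x\in(\mathbb Z')^3$ with $\sigma(x)=\pm\frac12$ labels the triangle
$$\{u:\ \sigma(u)=0,\ \ |u_i-x_i|\le\tfrac12\ \text{ for } i=1,2,3\}.$$
The triangle is *white* if $\sigma(x)=-\frac12$ and *black* if $\sigma(x)=\frac12$. A lozenge of *type* $i$ is a pair $(x,x+e_i)$, where $x$ is white and $e_i$ is the $i$th coordinate vector. Its short diagonal lies on the line $u_i=x_i+\frac12$. Tilings form a closed subset of the compact space of all sets of lozenges.

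For a pair of complex parameters $(z,z')$, the function $\Phi$ of the introduction has the expansion
$$
\Phi(x,y;w)=\sum_{n\ge\max(0,\,x-y)}\frac{w^n}{n!\,(n+y-x)!}\prod_{k\in\mathbb Z,\ x-n<k<y}(z+k)(z'+k). \tag{1.1}
$$
We take (1.1), continued analytically to $\mathbb C\setminus[1,\infty)$, as the definition for all $z,z'$. Termwise differentiation gives
$$
\partial_w\Phi(x,y;w)=\Phi(x-1,y;w). \tag{1.2}
$$
Throughout the paper $\mathbf z$ denotes three unordered pairs $(z_i,z'_i)$ such that
$$
p_1+p_2+p_3=0,\qquad p_i:=\tfrac12(z_i+z_i'). \tag{1.3}
$$
We write $\mathbf\Phi(x,y;w)=\prod_i\Phi_i(x_i,y_i;w)$.

**Proposition 1.1.** *Let $z_i>z_i'$ be integers, and let $H$ be the hexagon formed by the triangles with $-z_i<x_i<-z_i'$. The uniformly random tiling of $H$ contains given distinct lozenges $(x^1,y^1),\dots,(x^n,y^n)$ with probability*
$$
\det\Big[\int_1^0\mathbf\Phi(x^j,y^k;w)\,dw\Big]_{j,k=1}^n .
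$$

*Proof.* By [Ke], this probability is the corresponding minor of the inverse of the black–white adjacency matrix of $H$. That matrix is square, because the central symmetry of $H$ exchanges the colors. So it suffices to show that the integral is a right inverse.

Let $y,y'$ be black triangles of $H$. If $y'-e_i\notin H$, then its $i$th coordinate is $-z_i-\frac12$, and $\mathbf\Phi(y'-e_i,y;w)=0$ by (1.1). Hence, by (1.2), the sum of the integrals over the neighbors of $y'$ in $H$ equals
$$\mathbf\Phi(y',y;0)-\mathbf\Phi(y',y;1).$$
The first term vanishes unless $y_i\ge y_i'$ for all $i$, so it equals $\delta_{y'y}$.

For the second term use Euler's transformation
$$F(A,B;C;w)=(1-w)^{C-A-B}F(C-A,C-B;C;w).$$
In our case $C-B=y_i+z_i'+\frac12$ is a nonpositive integer. Therefore $\Phi_i(y_i',y_i;w)$ is a polynomial times $(1-w)^{y_i+y_i'+2p_i}$. The three exponents add up to $1$, so $\mathbf\Phi(y',y;1)=0$. ∎

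The Taylor coefficients in (1.1) are polynomials in the parameters. Thus $\mathbf\Phi$ is the analytic continuation of the integrand of Proposition 1.1 in the sense used in [BO1, §3].

**Definition 1.2.** A pair $(z,z')$ is in the *principal series* if $z'=\bar z\notin\mathbb R$. It is in the *complementary series* if $z,z'$ lie in a common interval $(m,m+1)$, $m\in\mathbb Z$. In both cases $(z+k)(z'+k)>0$ for all $k\in\mathbb Z$. We call $\mathbf z$ *admissible* if each of its pairs is in one of these series.

From now on $\mathbf z$ is admissible.

**Proposition 1.3.** *For white $x$ and black $y$, the integral*
$$
G(x,y)=\int_{-\infty}^0\mathbf\Phi(x,y;w)\,dw \tag{1.4}
$$
*converges absolutely.*

*Proof.* Put $\nu_i=\frac12|\operatorname{Re}(z_i-z_i')|$. The exponents of the hypergeometric equation at infinity give $\Phi_i=O(|w|^{x_i+p_i-1/2+\nu_i}\log|w|)$. Hence
$$\mathbf\Phi=O\big(|w|^{-2+\nu_1+\nu_2+\nu_3}\log^3|w|\big).$$
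Each $\nu_i$ is either $0$ or strictly less than $\operatorname{dist}(p_i,\mathbb Z)$. By (1.3), these three distances are the pairwise distances between three points of $\mathbb R/\mathbb Z$, so their sum is at most $1$. Thus $\nu_1+\nu_2+\nu_3<1$. ∎

The kernel $G$ has two evident properties. It is invariant under simultaneous permutations of the three coordinates and the three pairs of parameters. Also, translating both arguments by a lattice vector $(k_1,k_2,k_3)$ amounts to the substitution
$$
(z_i,z_i')\to(z_i+k_i,\ z_i'+k_i). \tag{1.5}
$$

## 2. The kernel and a second order difference operator

For $k\in\mathbb Z$ and $x\in\mathbb Z'$ define positive numbers
$$
a_i(k)=\sqrt{(z_i+k)(z_i'+k)},\qquad
\omega_i(x)=\sqrt{\Gamma(z_i+x+\tfrac12)\,\Gamma(z_i'+x+\tfrac12)} .
$$
On $(\mathbb Z')^3$ put $\omega(x)=\prod_i\omega_i(x_i)$ and introduce the weighted shifts
$$E_i\delta_x=a_i(x_i+\tfrac12)\,\delta_{x+e_i}.$$
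Let $K$ be the matrix $E_1+E_2+E_3$, acting from functions on white triangles to functions on black ones. For a lozenge $(x,y)$ we have
$$
K(y,x)=\omega(y)/\omega(x). \tag{2.1}
$$
Accordingly we set $\widetilde G(x,y)=\omega(x)G(x,y)/\omega(y)$.

To regularize the inverse of $K$, take $\varepsilon>0$ and consider the system
$$
Kf+\varepsilon g=v,\qquad K^*g=\varepsilon f. \tag{2.2}
$$
Fix a smooth function $\chi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

**Lemma 2.1.** *If $f,g,v\in\ell^2$ satisfy (2.2), then $\|f\|\le\|v\|/\varepsilon$. In particular, $f$ is determined by $v$.*

*Proof.* The weights $a_i$ grow linearly. So the commutator of $K$ with multiplication by $\prod_i\chi(x_i/R)$ is uniformly bounded and tends strongly to $0$ as $R\to\infty$. Hence $(Kf,g)=(f,K^*g)$, which gives $\varepsilon(\|f\|^2+\|g\|^2)=(v,g)$. ∎

**Proposition 2.2.** *For $v=\delta_y$ the system (2.2) has a solution in $\ell^2$, and $f(x)\to\widetilde G(x,y)$ as $\varepsilon\to0$.*

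*Proof.* For $r\ge0$ put $\xi=\tanh^2\frac r2$ and $w=\xi/(\xi-1)=-\sinh^2\frac r2$.

Consider first a single pair $(z,z')$, dropping the index $i$. By [BO1, (2.1)],
$$
u(x):=\psi_{-x}(y;z,z',\xi)=\frac{\omega(x)}{\omega(y)}\,\xi^{(y-x)/2}(1-\xi)^{x+p}\,\Phi(x,y;w).
$$
At $r=0$ we have $u=\delta_y$. By [BO1, (2.4) and Proposition 2.5], $u(x)$ decays exponentially in $|x|$, locally uniformly in $r$. Set
$$
h(x)=\frac{y+p-(x+p)\cosh r}{\sinh r}.
$$
Then (1.2) reads $\dot u=hu-Eu$, where the dot denotes $d/dr$. The three-term relation [BO1, Corollary 2.6] reads $(E+E^*)u=2hu$. Hence we also have $\dot u=E^*u-hu$.

Now multiply the three functions $u$. Let $A(r)$ and $B(r)$ be the restrictions of the product to white and black triangles. By (1.3), the sum $h_1+h_2+h_3$ equals $\frac12\coth\frac r2$ on white triangles and $-\frac12\tanh\frac r2$ on black ones. Therefore
$$
\dot A=K^*B-\tfrac12\coth\tfrac r2\,A,\qquad
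\dot B=-KA-\tfrac12\tanh\tfrac r2\,B, \tag{2.3}
$$
with $A(0)=0$ and $B(0)=\delta_y$. The derivative of $\|A\|^2+\|B\|^2$ is then at most $-\tanh\frac r2\,(\|A\|^2+\|B\|^2)$, so
$$
\|A\|^2+\|B\|^2\le q:=\cosh^{-2}\tfrac r2 . \tag{2.4}
$$

Define
$$
\alpha=\frac{\Gamma(1+\varepsilon)^2}{\Gamma(1+2\varepsilon)}\,q^\varepsilon F(\varepsilon,\varepsilon;1+2\varepsilon;q),\qquad
\beta=\frac q\varepsilon\,\frac{d\alpha}{dq}.
$$
The hypergeometric equation $(1-q)(q\,\partial_q)^2\alpha=\varepsilon^2\alpha$ gives
$$\dot\alpha=-\varepsilon\tanh\tfrac r2\,\beta,\qquad \dot\beta=-\varepsilon\coth\tfrac r2\,\alpha .$$
Both functions are $O(e^{-\varepsilon r})$ at infinity. As $r\to0$ we have $\alpha\to1$ and $\beta=O(|\log r|)$. By (2.4), the integrals
$$
f=\int_0^\infty\alpha\cosh\tfrac r2\,A\,dr,\qquad g=\int_0^\infty\beta\sinh\tfrac r2\,B\,dr
$$
converge in $\ell^2$. Using (2.3) and integrating by parts, we get
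$$
Kf=-\int_0^\infty\alpha\;d\big(\cosh\tfrac r2\,B\big)=\delta_y-\varepsilon g,\qquad
K^*g=\int_0^\infty\beta\;d\big(\sinh\tfrac r2\,A\big)=\varepsilon f .
$$
Finally, $0<\alpha\le1$, and $\alpha\to1$ pointwise as $\varepsilon\to0$. Since
$$
\cosh\tfrac r2\,A(r)(x)\,dr=-\frac{\omega(x)}{\omega(y)}\,\mathbf\Phi(x,y;w)\,dw,
$$
the claim follows from Proposition 1.3 by dominated convergence. ∎

For the second computation we cut the plane into rows. *Row* $t\in\mathbb Z$ consists of the lattice edges on the line $u_3=-t$. Such an edge has midpoint $(x_1,x_2,-t)$ with $x_1+x_2=t$. It separates the white triangle $(x_1,x_2,-t-\frac12)$ from the black triangle $(x_1,x_2,-t+\frac12)$, and we label both triangles by $(x_1,x_2)$.

Let $\mathcal H_t$ be the $\ell^2$ space of row $t$. The coordinate $x_1$ identifies it with $\ell^2(\mathbb Z')$. On $\mathcal H_t$ we have $K=E+\gamma_t$, where from now on
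$$
E=E_1+E_2:\ \mathcal H_t\to\mathcal H_{t+1},\qquad \gamma_t=\sqrt{(t-z_3)(t-z_3')}.
$$
Define a difference operator, acting within each row, by
$$
\begin{aligned}
Df(x_1,x_2)={}&a_1(x_1+\tfrac12)\,a_2(x_2-\tfrac12)\,f(x_1+1,x_2-1)\\
&+a_1(x_1-\tfrac12)\,a_2(x_2+\tfrac12)\,f(x_1-1,x_2+1)\\
&+\Big(\tfrac{1-(z_1-z_1')^2-(z_2-z_2')^2}4-2(x_1+p_1)(x_2+p_2)\Big)f(x_1,x_2).
\end{aligned}\tag{2.5}
$$
Let $D_t$ be its restriction to row $t$, and put $q_t=(t-p_3+\frac12)^2$.

**Proposition 2.3.** *The operator $D_t$ and all real polynomials in it are essentially selfadjoint on finitely supported functions. The closure of $E:\mathcal H_t\to\mathcal H_{t+1}$ satisfies*
$$
E^*E=D_t+q_t,\qquad EE^*=D_{t+1}+q_t . \tag{2.6}
$$
*Consequently, the partial isometry $V$ in the polar decomposition $E=V\sqrt{D_t+q_t}$ satisfies $V\varphi(D_t)=\varphi(D_{t+1})V$ for all bounded Borel functions $\varphi$.*

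*Proof.* As matrix identities, (2.6) are checked by direct multiplication.

Let $\chi_R$ be multiplication by $\chi(x_1/R)$. It commutes with $E_2$ and $E_2^*$. The $j$th derivative of $a_1(k)$ is $O(|k|^{1-j})$ for large $|k|$. By induction, every iterated commutator of $\chi_R$ with $E$ and $E^*$ is therefore a shift times a function of $x_1$ that is supported where $|x_1|\asymp R$ and has $j$th derivative $O(R^{-j})$. Such operators tend strongly to $0$. So, for a word $W$ in $E,E^*$,
$$
W\chi_Rf\to Wf\quad\text{in }\ell^2, \tag{2.7}
$$
provided that $W$ and all words obtained from it by deleting letters take $f$ into $\ell^2$.

Applied to one-letter words, (2.7) shows that finitely supported functions form a core for $E$ and $E^*$ on their maximal domains. Thus these operators are mutually adjoint. The closed forms $\|Ef\|^2-q_t\|f\|^2$ and $\|E^*f\|^2-q_{t-1}\|f\|^2$ on $\mathcal H_t$ agree on a common core. They therefore define the same selfadjoint extension of $D_t$, and it satisfies (2.6).

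The statement about $V$ follows from (2.6). It shows that $E$ and $E^*$ preserve the class of vectors lying in the domains of all powers of $D$. These vectors form a core for each polynomial in $D_t$, and (2.7) applies to them with any $W$. This proves essential selfadjointness. ∎

Introduce the linear functions
$$
\ell_t(c)=\frac{c+q_t}{\gamma_t\gamma_{t+1}} .
$$
As $t\to\pm\infty$ we have $\ell_t(c)=1+O(t^{-2})$, locally uniformly in $c$. So we may set
$$
L_t^-=\prod_{j<t}\ell_j,\qquad L_t^+=\prod_{j\ge t}\ell_j,\qquad L=L_t^-L_t^+,\qquad \Theta=\frac1{1+L}.
$$

**Lemma 2.4.** (i) *We have*
$$
\Theta(c)=\frac{2\sin\pi z_3\,\sin\pi z_3'}{\cosh(2\pi\sqrt c)+\cos\pi(z_3-z_3')}. \tag{2.8}
$$

(ii) *If $c\in\operatorname{Spec}D_s$, then all partial products of the sequences $\ell_s(c),\ell_{s+1}(c),\dots$ and $\ell_{s-1}(c),\ell_{s-2}(c),\dots$ are nonnegative. Hence $0<\Theta(c)\le1$. If moreover $c<-\frac14$, then $\Theta(c)=1$.*

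(iii) *There is $c_0$ such that $\ell_t(c)\ge1$ for all $t$ and all $c\ge c_0$.*

*Proof.* (i) The reflection formula gives
$$\prod_{t=-T}^{T-1}(t+a)=(-1)^T\,\Gamma(T)\Gamma(T+1)\,\frac{\sin\pi a}{\pi}\,(1+o(1)).$$
Apply this with $a=\frac12-p_3\pm i\sqrt c$ and with $a=-z_3,\,-z_3'$. We obtain
$$
L(c)=\frac{\cosh(2\pi\sqrt c)+\cos\pi(z_3+z_3')}{2\sin\pi z_3\,\sin\pi z_3'},
$$
which is equivalent to (2.8).

(ii) Evaluated at $D_s$, the partial products are positive multiples of $E^{*k}E^k$ and $E^kE^{*k}$. If $c<-\frac14$, then some $\ell_j(c)$ is negative. An earlier factor must then vanish, so $L(c)=0$.

(iii) This follows from $\gamma_t\gamma_{t+1}\le\frac12(\gamma_t^2+\gamma_{t+1}^2)=q_t+\mathrm{const}$. ∎

Let $\widetilde G_{ts}$ be the block of $\widetilde G$ with white argument in row $t$ and black argument in row $s$.

**Proposition 2.5.** *On finitely supported functions,*
$$
\widetilde G_{ts}=
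\begin{cases}
\dfrac{(-E)^{t-s}}{\gamma_s\cdots\gamma_t}\;\Theta(D_s),& t\ge s,\\[3mm]
-\dfrac{(-E^*)^{s-t}}{\gamma_t\cdots\gamma_s}\;(L_t^-L_s^+\Theta)(D_s),& t<s .
\end{cases}\tag{2.9}
$$

*Proof.* We first solve (2.2) with $D$ replaced by a real number $c$. Put
$$b_t=\sqrt{\max(0,c+q_t)},\qquad \bar\ell_t=\frac{b_t^2}{\gamma_t\gamma_{t+1}},\qquad \eta_t=\frac\varepsilon{\gamma_t},$$
where $0\le\varepsilon\le1$. The scalar system is
$$
\gamma_tf_t+b_{t-1}f_{t-1}+\varepsilon g_t=\delta_{ts},\qquad
\gamma_tg_t+b_tg_{t+1}=\varepsilon f_t . \tag{2.10}
$$
Consider the recurrences
$$
\rho_t=\eta_t+\frac{\bar\ell_t\,\rho_{t+1}}{1+\eta_{t+1}\rho_{t+1}},\qquad
\lambda_{t+1}=\eta_{t+1}+\frac{\bar\ell_t\,\lambda_t}{1+\eta_t\lambda_t}.
$$
For large $t$, the map $\rho_{t+1}\mapsto\rho_t$ does not expand the metric $|\log(\rho/\rho')|$ on $(0,\infty)$. It moves the point $1$ by $O(t^{-2})$, uniformly in $\varepsilon$ and locally uniformly in $c$. Hence the solutions normalized by $\rho_N=1$ converge, as $N\to+\infty$, to a nonnegative solution. The limit is continuous in $(\varepsilon,c)$ and satisfies $\rho_t=1+O(1/t)$ at $+\infty$. In the same way we obtain a solution $\lambda_t$ equal to $1+O(1/|t|)$ at $-\infty$.

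Substitution shows that (2.10) is solved by
$$
f_s=\frac1{\gamma_s(1+\lambda_s\rho_s)},
$$
$$
g_t=\rho_tf_t,\quad f_{t+1}=-\frac{b_t\,f_t}{\gamma_{t+1}+\varepsilon\rho_{t+1}}\qquad(t\ge s),
$$
$$
g_t=-\frac{b_t\,g_{t+1}}{\gamma_t+\varepsilon\lambda_t},\quad f_t=-\lambda_tg_t\qquad(t<s).
$$

We need two estimates. First, at both ends each step outward multiplies the absolute value by $1-(\frac12+\varepsilon)/|t|+O(t^{-2})$. So
$$
f_t,\ g_t=O(|t|^{-1/2-\varepsilon})\quad\text{locally uniformly in }c. \tag{2.11}
$$
Second, for fixed $t$, the function $f_t(c)$ is bounded on $\operatorname{Spec}D_s$ by a polynomial in $c$ that does not depend on $\varepsilon$. For $t\ge s$ this is clear. For $t<s$ and large $c$ it follows from the inequalities
$$\lambda_s|g_s|\le1/\gamma_s,\qquad \lambda_t|g_t|\le\frac{\gamma_{t+1}}{b_t}\,\lambda_{t+1}|g_{t+1}|.$$
For the remaining $c$ it follows by continuity, because $D_s$ is bounded below.

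We return to operators. Interpret $V^{-k}$ as $(V^*)^k$. By Proposition 2.3, for all $t$,
$$
EV^{t-s}=V^{t+1-s}\,b_t(D_s),\qquad E^*V^{t+1-s}=V^{t-s}\,b_t(D_s)
$$
on vectors $v\in\mathcal H_s$ of bounded spectral support. For such $v$ and $\varepsilon>0$, the functions with rows $V^{t-s}f_t(D_s)v$ and $V^{t-s}g_t(D_s)v$ solve (2.2). They lie in $\ell^2$ by (2.11). Now approximate $\delta_y$ by its spectral truncations. By Lemma 2.1 and the polynomial bound, row $t$ of the solution in Proposition 2.2 is $V^{t-s}f_t(D_s)\delta_y$.

By dominated convergence we may let $\varepsilon\to0$ in this expression. At $\varepsilon=0$ we have $\rho_t=\prod_{j\ge t}\bar\ell_j$ and $\lambda_t=\prod_{j<t}\bar\ell_j$. Therefore
$$
f_t=\frac{(-1)^{t-s}\,b_s\cdots b_{t-1}}{\gamma_s\cdots\gamma_t\,(1+\lambda_s\rho_s)}\quad(t\ge s),\qquad
f_t=-\frac{(-1)^{s-t}\,b_t\cdots b_{s-1}\,\lambda_t\rho_s}{\gamma_t\cdots\gamma_s\,(1+\lambda_s\rho_s)}\quad(t<s).
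$$
By Lemma 2.4(ii), on $\operatorname{Spec}D_s$ a negative factor $\ell_j$ can occur only after a zero factor, counting from $s$ outward. So we may replace $\bar\ell_j$ by $\ell_j$ in these formulas. This gives (2.9). ∎

## 3. The Gibbs measures

**Theorem 3.1.** *For every admissible $\mathbf z$ there is a unique probability measure $M_{\mathbf z}$ on lozenge tilings of the plane such that, for any distinct lozenges $(x^1,y^1),\dots,(x^n,y^n)$,*
$$
\operatorname{Prob}\{\text{all these lozenges occur}\}=\det\big[G(x^j,y^k)\big]_{j,k=1}^n , \tag{3.1}
$$
*with $G$ given by (1.4). It is a Gibbs measure.*

Let us call an edge of the lattice *crossed* if it is the short diagonal of a tile.

**Theorem 3.2.** *Under $M_{\mathbf z}$, the crossed edges of row $t$ form a determinantal process with correlation operator $\Theta(D_t)$, where $\Theta$ is given by (2.8). The same holds in the other two lattice directions, with the parameters permuted.*

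*Proof of Theorems 3.1 and 3.2.* We build a finite model with positive weights and show that its kernel converges to (2.9).

Put $U_{ts}=(-E)^{t-s}/(\gamma_s\cdots\gamma_t)$ for $t\ge s$, and $U_{ts}=0$ for $t<s$. Fix integers $N,T\ge1$. For $|t|\le T$, let $I_t$ be the part of row $t$ given by $-N<x_1<N+t+T$. Then $E$ maps $\ell^2(I_t)$ into $\ell^2(I_{t+1})$. The triangles labelled by the sets $I_t$ form a trapezoid.

Let $P_N$ be the projection of $\mathcal H_{-T}$ onto $\ell^2(I_{-T})$, and set
$$
Q=\gamma_{-T}\gamma_T\,U_{T,-T}^* .
$$
Define $\widehat K$ as the restriction of $K$ to the trapezoid, with one extra block $P_NQ$ going from the white triangles of row $T$ to the black triangles of row $-T$.

**Lemma 3.3.** *The matrix $\widehat K$ is invertible. There is a random patch in the trapezoid that covers all its triangles outside rows $\pm T$ and contains given distinct lozenges with probability*
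$$
\prod_jK(y^j,x^j)\cdot\det\big[\widehat K^{-1}(x^j,y^k)\big]. \tag{3.2}
$$
*Any two patches covering the same region occur in it with equal probability.*

*Proof.* Regard the entries of $\widehat K$ that correspond to lozenges as independent variables, and keep $Q$ fixed. The matrix is cyclic block bidiagonal with an odd number of diagonal blocks, each of which is a diagonal matrix. By the Cauchy–Binet formula,
$$
\det\widehat K=\sum\ \det Q(X_{-T},X_T)\ \prod_{t=-T}^{T-1}\det E(X_{t+1},X_t)\ \prod_{t=-T}^T\ \prod_{x\in I_t\setminus X_t}\gamma_t(x).
$$
The sum is over subsets $X_t\subseteq I_t$ of a common cardinality, and $\gamma_t(x)$ is the variable attached to the type 3 lozenge at $x$.

The block $E$ is bidiagonal. So $\det E(X_{t+1},X_t)$ is the weight of the unique matching of the white triangles $X_t$ with the black triangles $X_{t+1}$, or zero if there is no such matching. All minors of $Q$ are nonnegative, because $Q$ is a positive multiple of the product $(E^*)^{2T}$ of nonnegative bidiagonal matrices.

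Thus $\det\widehat K$ is a polynomial with nonnegative coefficients. Its monomials are the patches that leave uncovered exactly the black triangles $X_{-T}$ and the white triangles $X_T$. The term with all $X_t$ empty is positive. Normalizing the terms, we get a probability measure. Differentiating the determinant with respect to the variables of the given lozenges yields (3.2).

By (2.1), replacing a subpatch by another one covering the same region does not change the product of the weights. It does not change $X_{\pm T}$ either. This proves the last claim. ∎

**Lemma 3.4.** *If first $N\to\infty$ and then $T\to\infty$, then $\widehat K^{-1}\to\widetilde G$ entrywise.*

*Proof.* Let $\Lambda=\ell_{-T}\cdots\ell_{T-1}$. By (2.6), $QU_{T,-T}=\Lambda(D_{-T})\ge0$. Without the extra block, the inverse of $\widehat K$ would have blocks $U_{ts}$. Taking the extra block into account, we get
$$
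(\widehat K^{-1})_{ts}=U_{ts}-U_{t,-T}\,\big(1+P_N\Lambda(D_{-T})P_N\big)^{-1}P_N\,Q\,U_{Ts}.
$$
The nonnegative operators $P_N\Lambda(D_{-T})P_N$ converge to $\Lambda(D_{-T})$ on finitely supported functions. These form a core by Proposition 2.3. Hence the resolvents converge strongly [RS, Theorem VIII.25]. The other factors are band matrices. So the limit as $N\to\infty$ exists entrywise, and by the intertwining in Proposition 2.3 it equals
$$
U_{ts}-U_{t,-T}\,Q\,U_{Ts}\,\big(1+\Lambda(D_s)\big)^{-1}.
$$
By (2.6) again,
$$
U_{t,-T}\,Q\,U_{Ts}=
\begin{cases}
U_{ts}\,\Lambda(D_s),&t\ge s,\\[1mm]
\dfrac{(-E^*)^{s-t}}{\gamma_t\cdots\gamma_s}\,(\ell_{-T}\cdots\ell_{t-1}\cdot\ell_s\cdots\ell_{T-1})(D_s),&t<s.
\end{cases}
$$
Thus the limit is (2.9) with all infinite products restricted to $-T\le j<T$. As $T\to\infty$, the functions of $D_s$ involved converge pointwise on the spectrum. They are uniformly bounded there, by Lemma 2.4(ii), (iii) and the locally uniform convergence of the products. So the corresponding operators converge strongly. ∎

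We can now finish the proof. By Lemma 3.4 and (2.1), the probabilities (3.2) converge to the right-hand side of (3.1). Such probabilities determine a measure on the compact space of sets of lozenges, so the random patches converge in law. Every triangle is eventually covered exactly once, so the limit is a random tiling. The last claim of Lemma 3.3 passes to the limit and gives the Gibbs property. This proves Theorem 3.1.

Theorem 3.2 follows from the identity $\gamma_t\widetilde G_{tt}=\Theta(D_t)$ and the permutation symmetry of (1.4). ∎

**Remark 3.5.**

1. The operator $D$ is the Casimir operator in a tensor product of two $\mathfrak{sl}(2)$-modules, that is, a Hahn difference operator with complex parameters. The Hahn polynomials were applied to the ordinary hexagon in [Jo] and [Go]. In [BO3] they appear with complex parameters, but the number of particles in a row is still finite. Here it is infinite (Lemma 4.3).

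2. The relation between the z-measures and $SL(2)$ is due to Okounkov [Ok]. In that language the functions $\psi_a$ are matrix coefficients, and the proof of Proposition 2.2 integrates them against the Green function of the Dirac operator on the hyperbolic plane.

3. Formula (3.2) is obtained as in [Ke]. Correlation operators of the form $1/(1+L)$ are familiar from other models on a cylinder, such as the periodic Schur process [B].

4. In terms of the parameter $\xi$ of [BO1], the interval $0<w<1$ in Proposition 1.1 is the Krawtchouk range $\xi<0$. The half-line $w<0$ in (1.4) is the Meixner range $0<\xi<1$.

## 4. Limit regimes and extreme measures

We recall some facts about the gamma kernel [BO2], [Ol]. The difference operator
$$
D^\Gamma f(x)=a_1(x+\tfrac12)f(x+1)+a_1(x-\tfrac12)f(x-1)-2(x+p_1)f(x)
$$
on $\mathbb Z'$ is the operator $D(z_1,z_1',\xi)$ of [BO1] at $\xi=1$. It is essentially selfadjoint, and $0$ is not an eigenvalue. Its spectral projection onto $(0,\infty)$ is the *gamma kernel* $K^\Gamma$. The corresponding determinantal process is the limit of the z-measures $M_{z_1,z_1',\xi}$ as $\xi\to1$. The known expression for its density through the digamma function gives
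$$
K^\Gamma(x,x)-K^\Gamma(x+1,x+1)=\frac{C}{(z_1+x+\frac12)(z_1'+x+\frac12)},\qquad C>0. \tag{4.1}
$$

**Theorem 4.1.** (i) *Let $\min(|x_1|,|x_2|)\to\infty$. The probability that the edge $(x_1,x_2)$ is crossed tends to $1$ if $x_1x_2>0$, and to $0$ if $x_1x_2<0$.*

(ii) *View the set of crossed edges of row $t$ as a subset of $\mathbb Z'$ through the coordinate $x_1$. As $t\to-\infty$, this set converges in law to the gamma kernel process with parameters $(z_1,z_1')$. As $t\to+\infty$, its complement converges to the same process.*

(iii) *Let $z_i'=\bar z_i$ depend on $N$ so that $z_i/N\to\zeta_i$ with $\operatorname{Im}\zeta_i>0$. Then $M_{\mathbf z}$ converges to the translation invariant Gibbs measure with lozenge weights $|\zeta_1|,|\zeta_2|,|\zeta_3|$.*

By permutation symmetry, (i) covers all six sectors between the lines $u_i=0$, and (ii) covers all six rays.

*Proof.* We follow the approach of [Ol]. Suppose that selfadjoint operators $A_n$ converge to $A$ on a core of $A$, and that $c$ is not an eigenvalue of $A$. Suppose that $0\le\varphi_n\le1$ on $\operatorname{Spec}A_n$, and that on these sets $\varphi_n\to\mathbf 1_{(-\infty,c)}$ uniformly away from $c$. Then $\varphi_n(A_n)\to\mathbf 1_{(-\infty,c)}(A)$ strongly [RS, Theorems VIII.24, VIII.25]. We apply this to rescalings of $\Theta(D_t)$. The hypotheses on $\varphi_n$ hold by Lemma 2.4. Let $S$ denote the unit shift along a row.

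(i) Move the origin of the row to the given edge. By (2.5), $D_t/|x_1x_2|$ tends to $S+S^{-1}-2\operatorname{sgn}(x_1x_2)$. This operator has purely continuous spectrum, equal to $[-4,0]$ or $[0,4]$ according to the sign.

(ii) As $t\to+\infty$, we have $D_t/t\to D^\Gamma$, so $\Theta(D_t)\to1-K^\Gamma$. As $t\to-\infty$, we have $D_t/|t|\to-JD^\Gamma J$, where $J$ is multiplication by $(-1)^{x_1-1/2}$. So $\Theta(D_t)\to JK^\Gamma J$, which has the same principal minors as $K^\Gamma$.

(iii) Here $\gamma_t/N\to|\zeta_3|$ and $E/N\to E_\infty:=|\zeta_1|S+|\zeta_2|$. Hence $D_t/N^2\to E_\infty^*E_\infty-(\operatorname{Re}\zeta_3)^2$. By (2.8), $\Theta(N^2c)$ tends to the indicator of $c<(\operatorname{Im}\zeta_3)^2$. Therefore, for $t\ge s$,
$$
N\widetilde G_{ts}\to(-E_\infty)^{t-s}\,|\zeta_3|^{s-t-1}\,\mathbf 1\{E_\infty^*E_\infty<|\zeta_3|^2\}.
$$
The entries of the right-hand side are Fourier coefficients of $\big(|\zeta_3|+e^{i\phi}(|\zeta_1|e^{i\phi'}+|\zeta_2|)\big)^{-1}$, as one sees by integrating over $\phi$ first. These coefficients form the inverse Kasteleyn matrix that defines the translation invariant measure [Ke], [KOS].

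The condition $t\ge s$ means $y_3>x_3$. For any white $x$ and black $y$ we have $y_i>x_i$ for some $i$. So all entries converge, by symmetry. ∎

**Theorem 4.2.** *The measures $M_{\mathbf z}$ are pairwise disjoint.*

*Proof.* Fix $x_1\in\mathbb Z'$. Let $n_t$ be the indicator that the edge of row $t$ with this coordinate is crossed, and let $v_t\in\mathcal H_t$ be the delta function of that edge. We claim that
$$
\operatorname{Cov}(n_s,n_t)\to0\qquad\text{as }t\to+\infty,\ s\text{ fixed}. \tag{4.2}
$$
For $t>s$, (3.1) and (2.9) give
$$
\operatorname{Cov}(n_s,n_t)=\big(V^{t-s}\varphi_t(D_s)v_s,\ v_t\big)\cdot\big(V^{t-s}(L_s^-L_t^+\varphi_t)(D_s)v_s,\ v_t\big),
$$
where $\varphi_t=\sqrt{\ell_s\cdots\ell_{t-1}}\;\Theta$. By Lemma 2.4, both functions of $D_s$ here are bounded uniformly in $t$. Since $V$ intertwines spectral projections, for any $R$ the first factor is at most
$$
\mathrm{const}\cdot\big(\|\mathbf 1\{|D_s|>R\}v_s\|+\|\mathbf 1\{|D_t|\le R\}v_t\|\big).
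$$
The first term is small for large $R$. The second tends to $0$, because $D_t/t\to D^\Gamma$ and $0$ is not an eigenvalue of $D^\Gamma$. This proves (4.2).

Now take two different admissible triples. By symmetry we may assume that their first pairs differ. By (4.1) and Theorem 4.1(ii), for a suitable $x_1$ the expectations of $n_t$ under the two measures have different limits. By (4.2) we can choose $t_1<t_2<\cdots$ so that $|\operatorname{Cov}(n_{t_j},n_{t_k})|\le2^{-k}$ for $j<k$ under both measures. Then the averages $(n_{t_1}+\dots+n_{t_k})/k$ converge in probability to different constants. So the measures are disjoint. ∎

**Lemma 4.3.** *Almost surely under $M_{\mathbf z}$, each of the six lattice rays from the origin contains infinitely many crossed edges.*

*Proof.* By symmetry it suffices to consider the ray $x_1>0$ in row $0$. Take a smooth function $\phi$ of unit $L^2$ norm supported in $(1,2)$, and put
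$$f_R(x_1)=(-1)^{x_1-1/2}R^{-1/2}\phi(x_1/R).$$
Then $\|f_R\|\to1$. On row $0$ both coefficients of $E$ are $|x_1|+O(1)$, so $\|Ef_R\|=O(1)$.

By (2.6) and Markov's inequality, at least half of the spectral mass of $f_R$ for $D_0$ lies in a compact set independent of $R$. On that set $\Theta$ is bounded away from $0$. Thus $(\Theta(D_0)f_R,f_R)\ge\mathrm{const}>0$ for large $R$.

The vectors $f_R$ with $R=2^k$ have disjoint supports. So the restriction of $\Theta(D_0)$ to the ray has infinite trace, and the expected number of crossed edges is infinite. The kernel is Hermitian, so on every finite segment the variance of this number is at most its mean. The claim follows from Chebyshev's inequality. ∎

**Lemma 4.4.** *Suppose that a tiling has infinitely many crossed edges on each of the six rays from the origin. Then any patch that occurs in some tiling of the plane can be created in it by changing finitely many tiles.*

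*Proof.* We use height functions [Th]. Orient the lattice edges counterclockwise around white triangles, and let $d_1,d_2,d_3$ be the resulting three edge vectors. A *height function* is a function $h$ on vertices, with $h(0)\in3\mathbb Z$, whose increment along each oriented edge is $1$ or $-2$. Up to additive constants these correspond to tilings, the increment $-2$ marking the crossed edges. All height functions are congruent modulo $3$, so they are closed under pointwise maximum and minimum.

Let $d(u,v)$ be the length of a shortest oriented path from $u$ to $v$. Then $h^+(v)=d(0,v)$ and $h^-(v)=-d(v,0)$ are height functions. Let $h$ be the height function of the given tiling, with $h(0)=0$.

Write a vertex as $v=md_i+nd_j$ with $m,n\ge0$. The difference $h^+(v)-h(v)$ is three times the number of crossed edges on any shortest oriented path from $0$ to $v$. One such path begins with the segment $[0,md_i]$, and another begins with $[0,nd_j]$. Hence $h^+-h\to+\infty$ at infinity. The three opposite rays give $h-h^-\to+\infty$ in the same way.

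Let $h'$ be a height function of a tiling containing the desired patch. Put
$$\overline h=\max(h,\,h^-+3k),\qquad \underline h=\min(h,\,h^+-3k).$$
Both functions coincide with $h$ outside a finite set. For large $k$ we have $\underline h\le h'\le\overline h$ at the vertices of the patch. Then $\max(\underline h,\min(h',\overline h))$ defines the required tiling. ∎

**Theorem 4.5.** *Almost every extreme component of $M_{\mathbf z}$ has full support and is not invariant under any nonzero translation. There is a continuum of extreme Gibbs measures with these two properties.*

*Proof.* By Lemma 4.3, almost every component $\mu$ is concentrated on tilings to which Lemma 4.4 applies. Let $P$ be a patch occurring in some tiling. Then $\mu$-almost every tiling contains a patch whose region can be retiled so as to include $P$. There are countably many patches, so one of these has positive probability. By the Gibbs property its retiling has the same probability. Thus $P$ has positive probability, and $\mu$ has full support.

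By (1.5), a nonzero translate of $M_{\mathbf z}$ is a measure of the same family with different parameters. If a set of components of positive mass were invariant under this translation, the two measures would not be disjoint. This would contradict Theorem 4.2. There are countably many translations, so the first claim follows.

Finally, the extreme measures with both properties form a Borel set. By Theorem 4.2 it carries uncountably many pairwise disjoint mixing measures. So it is uncountable, and hence has the cardinality of the continuum. ∎

**Remark 4.6.**

1. By (1.5), the real parts of the $\zeta_i$ in Theorem 4.1(iii) are the macroscopic coordinates of the point of observation. If the imaginary parts satisfy the strict triangle inequalities, then so do the numbers $|\zeta_i|$, at every point. Thus a large complex hexagon of this kind has no arctic curve. It is liquid on the whole plane, with a nonconstant slope.

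2. By analogy with [BO3], we expect that $M_{\mathbf z}$ is not extreme, and that its decomposition is governed by a determinantal process on the circle of directions at infinity. We have not proved this.
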